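\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\lalg}{\mathfrak{g}}
\newcommand{\slc}{\mathfrak{sl}_2(\C)}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ptl}{\partial}
\newcommand{\varep}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\tPhi}{\widetilde{\Phi}}
\DeclareMathOperator{\Tr}{Tr}
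\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[YM heat flow with white noise initial data]{The Yang--Mills heat flow with white noise initial data at fixed coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
White noise is scaling-critical initial data for the Yang--Mills heat flow in two dimensions, as the Gaussian free field is in four. We study the $\mathrm{SU}(2)$ flow on the two-dimensional torus started from $g$ times white noise mollified at scale $1/N$, where the coupling $g>0$ is fixed and arbitrary. We prove that the flows are tight along most dyadic values of $N$, with bounds that do not depend on $g$. The resulting limits are almost surely non-flat solutions, and they are independent of the white noise. No subsequence converges in probability. The proof does not expand around the linear heat flow. It uses a logarithmic bound for random holomorphic frames, a multiscale argument that removes the logarithm, and a Ward identity.
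\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\lalg=\mathfrak{su}(2)$ and $\T^d=\R^d/\Z^d$. By a \emph{connection}, or a $1$-form, we mean a function $A=(A_1,\dots,A_d):\T^d\to\lalg^d$. It defines covariant derivatives $\nabla_j=\ptl_j+[A_j,\cdot\,]$ and a curvature $F_{ij}=\ptl_iA_j-\ptl_jA_i+[A_i,A_j]$. The Yang--Mills heat flow is the equation $\ptl_tA_i=\sum_j\nabla_jF_{ji}$. When $d=2$ we write $F=F_A=F_{12}$, and the equation becomes
\begin{equation}\label{eq:YM}\tag{YM}
\ptl_tA_1=-\nabla_2F,\qquad \ptl_tA_2=\nabla_1F.
\end{equation}

Charalambous and Gross \cite{CG} and L\"uscher \cite{Lus} proposed this flow as a gauge covariant way of smoothing quantum gauge fields. To carry this out, one must start the flow from a random distribution. Consider Gaussian data with covariance $g^2(-\Delta)^{-\alpha/2}$. Cao and Chatterjee \cite{CC1} constructed local solutions for $\alpha>\max\{d-4/3,d/2\}$. This covers the three-dimensional Gaussian free field (GFF), which was also treated by Chandra, Chevyrev, Hairer and Shen \cite{CCHS}, and it leads to state spaces for three-dimensional Yang--Mills theory \cite{CC2,CCHS}. Chevyrev and Mirsajjadi \cite{CM1,CM2} then reached the whole subcritical range $\alpha>d-2$.

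At the critical value $\alpha=d-2$, the data have the same scaling as the equation, and the coupling $g$ is dimensionless. In $d=4$ the critical data are the GFF, and in $d=2$ they are white noise. The arguments above subtract finitely many Picard iterates, and so they stop short of this case. It is pointed out in \cite{CM1} that a critical theory should have to use the specific structure of the equation. For scalar reaction-diffusion equations, critical data have been treated when the coupling tends to zero logarithmically with the cutoff \cite{GRZ,CD}. We are not aware of an earlier result on the non-abelian Yang--Mills flow with critical Gaussian data at fixed coupling.

This paper treats the critical problem in $d=2$ at every fixed coupling. The flow does have non-trivial limits as the cutoff is removed. Unlike in the subcritical case, these limits exist only in law, and they retain no information about the initial data.

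\subsection{The main result}

From now on $d=2$. A \emph{solution} on $[0,T]\times U$, where $U$ is a torus or a closed disc, is a function $A\in C^1([0,T],C^4(U,\lalg^2))$ satisfying \eqref{eq:YM}. A gauge transformation $\sigma:\T^2\to\mathrm{SU}(2)$ acts by $A^\sigma=\sigma^{-1}A\sigma+\sigma^{-1}d\sigma$. For a polygonal loop $\gamma$, the Wilson loop $W_\gamma(A)\in[-2,2]$ is the trace of the holonomy of $A$ around $\gamma$.

We use the following classical theorem. Global existence is due to Donaldson \cite{Don} and R\aa de \cite{Rade}. The statements on regularity and dependence on the data come from the usual contraction argument in the DeTurck gauge.

\begin{theorem}\label{thm:classical}
For each $A^0\in H^{12}(\T^2,\lalg^2)$ there is a unique solution $A$ on $[0,\infty)\times\T^2$ with $A(0)=A^0$. It is gauge covariant, and $A(t)$ is gauge equivalent to a smooth connection for $t>0$. For each $T$, the map $A^0\mapsto A$ is continuously differentiable from $H^{12}$ to $C^1([0,T],C^4)$.
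\end{theorem}

We work in a two-dimensional version of the state space of \cite{CC2}.

\begin{definition}
Let $\mc X$ be the set of functions $X$ from $(0,\infty)$ to gauge orbits of smooth connections such that, for $t<t'$, the flow carries $X(t)$ to $X(t')$ in time $t'-t$. A solution $A$ defines an element $[A]\in\mc X$. We call $X$ \emph{flat} if $F_{X(t)}=0$ for all $t$. Set
\[
\|X\|_*:=\sup_{0<t\le1}t^5\|F_{X(t)}\|_\infty .
\]
We give $\mc X$ the topology generated by the functions $W_\gamma(X(t))$, where $t$ and the vertices of $\gamma$ are rational.
\end{definition}

These functions separate points \cite{Sen}, so $\mc X$ is a subspace of $[-2,2]^{\N}$. The sets $\{\|X\|_*\le M\}$ are compact (Lemma \ref{lemma:compact}).

Let $\sigma_3=\mathrm{diag}(1,-1)$. For $j=1,2$, the function $\sigma(x)=\exp(i\pi x_j\sigma_3)$ is periodic only up to sign, but $A^\sigma$ is still a connection on $\T^2$. We call these two maps $A\mapsto A^\sigma$ the \emph{center transformations}. They commute with the flow. The $j$th one multiplies $W_\gamma$ by $(-1)^{n_j}$, where $(n_1,n_2)\in\Z^2$ is the homotopy class of $\gamma$.

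Let $\xi$ be a $\lalg^2$-valued white noise on $\T^2$, where $\lalg$ has the inner product $-\Tr(XY)$. Fix a mollifier $\rho:\R^2\to\R$ with the following properties.
\begin{enumerate}[label=(\Alph*)]
\item\label{ass:A} (Finite range). $\rho$ is even, is supported in the unit disc, and has integral $1$.
\item\label{ass:B} (Ellipticity). For some $s\ge20$ and $c,C>0$, we have $\hat\rho(p)\ge c(1+|p|)^{-s}$ and $|\nabla^j\hat\rho(p)|\le C(1+|p|)^{-s-j}$ for $j=0,1,2$.
\end{enumerate}
An example is the kernel of $(1-\Delta)^{-s/2}$, multiplied by a smooth positive definite bump function and normalized. For $g>0$ and $N\ge1$, let
\[
\bA^0_N:=g\,\rho_N*\xi,\qquad \rho_N(x):=N^2\rho(Nx),
\]
and let $\bA_N$ be the solution with initial data $\bA_N^0$. Then $\bA_N^0\to g\xi$ almost surely as distributions. There is no renormalization.

\begin{theorem}\label{thm:main}
Let $g>0$ be arbitrary.
\begin{enumerate}[label=\textup{(\roman*)}]
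\item \textup{(Tightness).} For every $\varep>0$ there is a number $M$, depending on $\varep$ and $\rho$ but not on $g$, such that
\begin{equation}\label{eq:main}
\limsup_{n\to\infty}\frac1n\sum_{j=1}^n\p\big(\|\bA_{2^j}\|_*>M\big)\le\varep .
\end{equation}
Moreover, there is a set $J\subseteq\N$ of lower density at least $1-\varep$ such that the random variables $\|\bA_{2^j}\|_*$, $j\in J$, are tight.
\item \textup{(The limits).} Every sequence $N\to\infty$ along which $\|\bA_N\|_*$ is tight has a subsequence along which $(\xi,[\bA_N])$ converges in law to a pair $(\xi,\bX)$ with $\bX\in\mc X$. For every such limit, $\bX$ is almost surely not flat, $\bX$ is independent of $\xi$, and the law of $\bX$ is invariant under the center transformations.
\item \textup{(No pathwise limit).} There is no sequence $N\to\infty$ along which $[\bA_N]$ converges in probability in $\mc X$.
\end{enumerate}
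\end{theorem}

If we allow a logarithmic loss, we get the scale invariant curvature bound for all large $N$. The coupling may even diverge.

\begin{theorem}\label{thm:log}
There are $C$ and $N_0$, depending only on $\rho$, such that for all $N\ge N_0$ and $g\in[N^{-1},N]$,
\[
\p\Big(\sup_{0<t\le1}t\|F_{\bA_N(t)}\|_\infty>C(\log N)^6\Big)\le N^{-9}.
\]
\end{theorem}

\begin{remark}
These are non-abelian effects. For the group $\mathrm U(1)$ the equation is linear, the flows converge almost surely to a function of $\xi$, and the curvature is proportional to $g$. The uniformity in $g$ also needs the randomness, since \eqref{eq:YM} has stationary solutions with arbitrarily large curvature.
\end{remark}

\begin{remark}
We do not prove tightness along all $N$, uniqueness of the limit, or any statement in $d\ge3$. The proof of tightness uses that the group is $\mathrm{SU}(2)$. The physics literature \cite{NTW,KN} suggests that the limit does not depend on $g$ and is described by the $\mathrm{SL}_2(\C)/\mathrm{SU}(2)$ Wess--Zumino--Witten model, of which \cite{GKR} gives a probabilistic construction. We neither use nor prove this.
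\end{remark}

\begin{remark}
Limits that are independent of the original noise are known for other equations when a Picard iterate has divergent variance; see Hairer \cite{Hai} and Li, Li, Oh and Tzvetkov \cite{LLOT}. In those works the noise is multiplied by a vanishing constant, which keeps the problem perturbative. Bringmann, Cao, Hairer and Zhao \cite{BCHZ} use randomness to move away from stationary solutions in their global theory for the two-dimensional Yang--Mills--Higgs Langevin dynamic, which is subcritical.
\end{remark}

Here is an outline of the proof. By the work of Atiyah and Bott \cite{AB} and Donaldson \cite{Don}, the two-dimensional flow preserves the holomorphic structure defined by the connection. Thus a holomorphic frame $m$ for the initial data can be carried along the flow, and $\log|m|^2$ is then a nonnegative subsolution of the heat equation. We show that this subsolution must drop by a large amount wherever $t|F|$ is large.

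Next we show that $\log|m|^2\le C\log N$ at time zero. The frame is a meromorphic function of the complex Gaussian field $A_1+iA_2$. Its derivative with respect to this field has size $|m|^2$, because the group is non-abelian. On the other hand, the derivative of a meromorphic function is rarely much larger than the function. This forces $|m|\le N^C$. The idea is that of Nevanlinna's lemma on the logarithmic derivative \cite{Hay}, combined with a use of subharmonicity that goes back to Herman \cite{Her}.

So the subsolution can drop by at most $C\log N$ in total, over about $\log N$ scales. Using the independence of the data in disjoint regions, we deduce that $t|F|$ is of order one at most scales. In being averaged over scales, this bound resembles the coarsening estimates of Kohn and Otto \cite{KO}.

Finally, we show that adding a smooth $1$-form to the data is nearly the same, in law, as applying a rapidly oscillating random gauge transformation. The small parameter is the reciprocal of $\sum_{1\le|q|\le\sqrt N}|q|^{-2}\asymp\log N$. This gives the independence and the center symmetry, and non-flatness follows from the latter. The action of the gauge group on unmollified white noise is classical; see \cite{Wal} and the references there. The mollifier breaks this symmetry, and we repair it with complex gauge transformations.

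\subsection{Additional notation}

For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|_{\rm op}$ is the operator norm. We fix an orthonormal basis $S^1,S^2,S^3$ of $\lalg$. For $X\in\lalg$ and $k\in\mathrm{SL}_2(\C)$,
\begin{equation}\label{eq:su2}
|Xk|=|kX|=\tfrac1{\sqrt2}|X||k|,\qquad \max_\nu|k^{-1}S^\nu k|\ge c|k|^2,\qquad \sum_\nu[S^\nu,[S^\nu,X]]=-4X.
\end{equation}
We identify $\R^2$ with $\C$, and a $1$-form $A$ with the $\slc$-valued function $a=A_1+iA_2$. We write $\bar\nabla=\nabla_1+i\nabla_2$ and $2\bar\ptl=\ptl_1+i\ptl_2$. Then \eqref{eq:YM} reads $\ptl_ta=i\bar\nabla F$. Functions on a torus are also viewed as periodic functions on $\R^2$.

The closed disc is $B_r(x)$, and $P_r(t,x)=[t-r^2,t]\times B_r(x)$ is a \emph{cylinder}. The \emph{deficit} of a function $u$ on a cylinder $P$ is
\[
\dfc_Pu:=\sup_Pu-\frac1{|P|}\int_Pu .
\]
A \emph{subsolution} is a continuous function with $\ptl_tu\le\Delta u$ in the sense of distributions. The derivative of a function $\Psi$ in the direction $V$ is $D\Psi[V]$. Constants $c,C$ may change from line to line. They depend at most on $\rho$, unless we say otherwise.

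\subsection{Organization of the paper}

Section \ref{sec:det} states the deterministic estimates, which are proved in Appendix \ref{app}. Section \ref{sec:outline} states three probabilistic propositions and deduces Theorems \ref{thm:main} and \ref{thm:log} from them. The three propositions are proved in Section \ref{sec:tech}.

\section{Deterministic results}\label{sec:det}

Let $A,A'$ be solutions on the same region, with curvatures $F,F'$. For a matrix-valued function $k$, put
\[
\nabla_jk:=\ptl_jk+A'_jk-kA_j,\qquad \mc Fk:=F'k-kF.
\]

\begin{definition}
A \emph{link} from $A$ to $A'$ is an $\mathrm{SL}_2(\C)$-valued function $k\in C^1_tC^3_x$ with $\bar\nabla k=0$ and $\ptl_tk=-i\mc Fk$.
\end{definition}

A link from the zero connection to $A$ is thus a moving holomorphic frame. The first lemma is essentially contained in \cite{Don}.

\begin{lemma}\label{lemma:link}
If $k(0)$ is $C^3$ with $\det k(0)=1$ and $\bar\nabla k(0)=0$, then the solution of $\ptl_tk=-i\mc Fk$ is a link. Links can be composed and inverted. The functions $|F|$, $\log|k|^2$ and $\log\|k\|_{\rm op}$ are subsolutions.
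\end{lemma}

In particular, $\|F(t)\|_\infty$ is non-increasing for a solution on a torus. The main deterministic estimate is the following. It involves only the deficit of $\log|k|^2$, and not its size.

\begin{prop}\label{prop:curv}
Let $k$ be a link from $A$ to $A'$ on $P=P_r(t,x)$. Then
\[
r^2|F'(t,x)|\le C\big(1+\dfc_P\log|k|^2\big)^2+Cr^2\sup_P|F|.
\]
\end{prop}

If $A(0)=A'(0)$, let $k$ be the link with $k(0)=I$, and set $\dist(A,A'):=\log\|k\|_{\rm op}$. This is a nonnegative subsolution that vanishes at time zero. It is symmetric and satisfies the triangle inequality pointwise. The next lemma says that the flow is local, even though the curvature may be very large at early times.

\begin{lemma}\label{lemma:local}
Let $A,A'$ be solutions on $[0,1]\times B_1(0)$ with $A(0)=A'(0)$ and $t^5(|F|+|F'|)\le y$. Then
\[
\dist(A,A')\le Cye^{-c/t}\ \text{ on }B_{1/2}(0),\qquad |\nabla k|\le C_ye^{-c/t}\ \text{ on }B_{1/4}(0).
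\]
Consequently, if two solutions on $\T^2$ satisfy $\|A\|_*,\|A'\|_*\le M$ and have the same initial data on the $\delta$-neighborhood of a loop $\gamma$, then $W_\gamma(A(t))-W_\gamma(A'(t))\to0$ as $t\to0$, at a rate depending only on $M,\delta,\gamma$.
\end{lemma}

We now define a measure of the size of the curvature that depends only on the initial data in a disc.

\begin{definition}\label{def:Y}
Given initial data $A^0$, let
\[
Y(x,r):=\inf_{A'}\ \sup_{(0,r^2]\times B_r(x)}r^2(t/r^2)^5|F_{A'}|,
\]
where the infimum is over all solutions $A'$ on $[0,r^2]\times B_r(x)$ with $A'(0)=A^0$ on $B_r(x)$. No boundary condition is imposed.
\end{definition}

This quantity is invariant under the scaling $A\mapsto\lambda A(\lambda^2t,\lambda x)$ of the equation, if the disc is rescaled too. The set of data with $Y(x,r)<y$ is the projection of a Borel subset of a Polish space. So $Y(x,r)$ is measurable once the probability space is completed.

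\begin{prop}\label{prop:glue}
Let $A$ be a solution on $[0,\infty)\times\T^2$. If $Y(x,1/8)<y$ for all $x\in2^{-9}\Z^2$, then $\|A\|_*\le C(1+y)^2$.
\end{prop}

An \emph{observable} is a function of the initial data of the form
\[
\Phi(A^0)=\varphi\big(W_{\gamma_1}(A(t_1)),\dots,W_{\gamma_l}(A(t_l))\big),
\]
with $\varphi$ smooth and $t_1,\dots,t_l>0$. Observables are gauge invariant. They are also Lipschitz in the directions of complex gauge transformations.

\begin{lemma}\label{lemma:complex}
Let $\Phi$ be an observable, $A^0\in H^{14}$ and $\eta\in H^{15}(\T^2,\slc)$. Regard $\bar\nabla\eta=2\bar\ptl\eta+[a^0,\eta]$ as a $1$-form. Then
\[
|D\Phi(A^0)[\bar\nabla\eta]|\le C_\Phi\big(1+\|F_{A^0}\|_\infty\big)^{1/2}\|\eta\|_{L^2}.
\]
\end{lemma}

\begin{lemma}\label{lemma:compact}
For each $M$, the set $\{X\in\mc X:\|X\|_*\le M\}$ is compact.
\end{lemma}

\section{Outline of intermediate results and proof of Theorem \ref{thm:main}}\label{sec:outline}

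\subsection{Holomorphic frames}\label{sec:frames}

For the first two propositions we rescale so that the mollifier has range one. Let $\xi$ be white noise on $\T_L^2=\R^2/L\Z^2$, and let $\bA$ be the solution with initial data $\bA^0=g\rho*\xi$. When $L=N$, the field $N\bA(N^2t,Nx)$ has the law of $\bA_N$. Put $\ell:=L/(\log L)^2$.

\begin{prop}\label{prop:w}
There are $C_*$ and $L_0$, depending only on $\rho$, such that the following holds for $L\ge L_0$ and $g\in[L^{-1},L]$. With probability at least $1-CL^{-10}$, there is a subsolution $w$ on $[0,\ell^2]\times\R^2$ such that $0\le w\le C_*\log L$ and
\begin{equation}\label{eq:w}
r^2|F_{\bA}(t,x)|\le C\big(1+\dfc_{P_r(t,x)}w\big)^2\quad\text{whenever }P_r(t,x)\subseteq[0,\ell^2]\times B_\ell(0).
\end{equation}
\end{prop}

\subsection{Removing the logarithm}

By Assumption \ref{ass:A}, the variable $Y(x,r)$ for the data $\bA^0$ depends only on $\xi$ in $B_{r+1}(x)$. For $i\ge1$ and $L\ge2^{i+3}$, the law of $Y(x,2^i)$ therefore does not depend on $x$ or $L$. Let $Y_i$ be a random variable with this law.

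\begin{prop}\label{prop:density}
For every $p\in(0,1)$ there is a number $y$, depending only on $p$ and $\rho$, such that for every $g>0$ the set $\{i:\p(Y_i>y)>p\}$ has upper density at most $p$.
\end{prop}

\subsection{Loss of memory}

We now return to the unit torus.

\begin{prop}\label{prop:ward}
Fix $g>0$ and an observable $\Phi$. Let $\bA'_N$ be either $\bA_N^0+B$, where the $1$-form $B$ is a fixed trigonometric polynomial, or the image of $\bA_N^0$ under a center transformation. Then for large $N$,
\[
|\E\Phi(\bA_N')-\E\Phi(\bA_N^0)|\le C_{g,\Phi,B}\frac{\log\log N}{\sqrt{\log N}}.
\]
\end{prop}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:log}}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Take $L=N$. On the event of Proposition \ref{prop:w}, inequality \eqref{eq:w} with $r=\sqrt t$ gives $t|F_{\bA}|\le C(\log L)^2$ on $(0,\ell^2/4]\times B_{\ell/2}(0)$. Cover $\T^2_L$ by $C(\log L)^4$ translates of this disc and take a union bound. Since $\|F_{\bA}(t)\|_\infty$ is non-increasing, we get $t\|F_{\bA}(t)\|_\infty\le C(\log L)^6$ for $t\le L^2$. Now rescale.
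\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) By Proposition \ref{prop:glue} and scaling, for $j\ge4$,
\[
\p\big(\|\bA_{2^j}\|_*>C(2+y)^2\big)\le2^{18}\,\p(Y_{j-3}>y).
\]
Proposition \ref{prop:density} with $p=2^{-19}\varep$ gives \eqref{eq:main}.

By \eqref{eq:main} and Markov's inequality, for each $l\ge1$ there is $M_l$ such that the set $E_l=\{j:\p(\|\bA_{2^j}\|_*>M_l)>2^{-l}\}$ has upper density at most $\varep2^{-l-1}$. By increasing $M_l$ we can remove any finite set from $E_l$. So we may assume that $|E_l\cap[1,n]|\le\varep2^{-l}n$ for all $n$. Take $J=\N\setminus\bigcup_lE_l$.

(ii) By Lemma \ref{lemma:compact} and Prokhorov's theorem, a subsequence of $[\bA_N]$ converges in law to some $\bX$. Its law is invariant under the center transformations, by Proposition \ref{prop:ward}.

Let $B$ be a trigonometric polynomial and $h=B/g$. The solution $h_N$ of $g\rho_N*h_N=B$ converges to $h$ in $L^2$. So the Cameron--Martin formula and Proposition \ref{prop:ward} show that, as $N\to\infty$ through all values,
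\begin{equation}\label{eq:indep}
\E[\Psi(\xi)\Phi(\bA^0_N)]-\E[\Psi(\xi)]\,\E[\Phi(\bA_N^0)]\to0
\end{equation}
for $\Psi=\exp\langle\xi,h\rangle$. These functions span a dense subspace of $L^1$, so \eqref{eq:indep} holds for all integrable $\Psi$. This gives the joint convergence and the independence.

We turn to non-flatness. Fix $n$ and a class $v\in\{(1,0),(0,1),(1,1)\}$. Take parallel closed geodesics $\gamma_1,\dots,\gamma_n$ in this class, passing through rational points, whose $2\delta$-neighborhoods are disjoint for some $\delta>0$. Let $\xi^1,\dots,\xi^n$ be independent white noises such that $\xi^i=\xi$ on the $i$th neighborhood, and let $\bA^i_N$ be the corresponding flows. Given $M$, Lemma \ref{lemma:local} provides a rational $t>0$ such that, for $N>1/\delta$,
\[
|W_{\gamma_i}(\bA_N(t))-W_{\gamma_i}(\bA^i_N(t))|\le1/4\quad\text{if }\|\bA_N\|_*,\|\bA_N^i\|_*\le M .
\]
By center symmetry, $W_{\gamma_i}(\bX(t))$ has a symmetric law. So $\limsup_N\p(W_{\gamma_i}(\bA_N^i(t))\ge1/4)\le1/2$ along the subsequence. By independence and the portmanteau theorem,
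\[
\p\Big(\min_iW_{\gamma_i}(\bX(t))>1/2\Big)\le2^{-n}+(n+1)\sup_N\p(\|\bA_N\|_*>M),
\]
where the supremum is over the subsequence. If $\bX$ is flat, then $W_{\gamma_i}(\bX(t))$ is a number $W_v$ that does not depend on $i$ or $t$. Letting $M\to\infty$ and then $n\to\infty$, we find that $\p(\bX\text{ flat},\ W_v\ge1)=0$. By center symmetry, the same holds for $W_v\le-1$.

The holonomies of a flat connection around the two coordinate circles commute. So the three numbers $W_v$ have the form $2\cos\theta$, $2\cos\theta'$ and $2\cos(\theta+\theta')$. If $|\cos\theta|,|\cos\theta'|<1/2$, then $|\cos(\theta+\theta')|>3/4-1/4$. Hence some $|W_v|$ is at least $1$, and $\p(\bX\text{ flat})=0$.

(iii) Suppose that a subsequence converges in probability to $\bX$. Then $\bX$ is a function of $\xi$, and it is independent of $\xi$ by \eqref{eq:indep}. So it is deterministic. By Proposition \ref{prop:ward} and continuity in $\gamma$, we have $W_\gamma(\bX(1))=0$ for every polygonal loop whose class is not in $2\Z^2$.

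No connection has this property. Let $U,V$ be the holonomies around the coordinate circles through $0$, viewed as unit quaternions. Since $U$, $V$ and $UV$ are traceless, they form an orthonormal basis of the imaginary quaternions, and $UVU^{-1}V^{-1}=-1$. If $Z$ is the holonomy of a contractible loop based at $0$, then $ZU$, $ZV$ and $ZUV$ are traceless too. So $Z=\pm1$, and contracting the loop shows that $Z=1$. This is a contradiction, because the commutator of the coordinate circles is contractible.
\end{proof}

\section{Technical proofs}\label{sec:tech}

\subsection{Holomorphic frames}

A centered Gaussian vector $a$ in a complex Banach space is \emph{circular} if $e^{i\theta}a$ has the law of $a$ for all $\theta$. We write $\|b\|_{\rm CM}$ for the Cameron--Martin norm.

\begin{lemma}\label{lemma:nev}
Let $a$ be a circular Gaussian vector in a separable complex Banach space. Let $\mc P$ be an entire function on this space with $\mc P(0)=1$ and $\log|\mc P(\cdot)|\le H(1+\|\cdot\|)^4$. Then $\mc P(a)\ne0$ almost surely, and
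\[
\E\left|\frac{D\mc P(a)[b]}{\mc P(a)}\right|\le CH\|b\|_{\rm CM}\,\E(1+\|a\|)^4 .
\]
\end{lemma}

\begin{proof}
After normalizing $b$, write $a=a'+\zeta b$, where $a'$ is circular and $\zeta$ is an independent standard complex Gaussian. Both $\E\|a'\|^4$ and $\|b\|^4$ are at most $\E\|a\|^4$. Averaging $\log|\mc P(e^{i\theta}a')|$ over $\theta$ and using subharmonicity gives $\E\log|\mc P(a')|\ge0$. So $f(z)=\mc P(a'+zb)$ satisfies $f(0)\neq0$ almost surely, and then $f(\zeta)\ne0$ almost surely.

Let $T_R=\sup_{|z|\le4R}\log|f(z)/f(0)|$. By Jensen's formula, $f$ has at most $CT_R$ zeros $z_j$ in the disc of radius $2R$, and the average of $|\log|f/f(0)||$ over the boundary of that disc is at most $2T_R$. Differentiating the Poisson--Jensen formula gives $|f'/f|\le CT_R/R+\sum_j|z-z_j|^{-1}$ for $|z|\le R$. Hence $\int_{|z|\le R}|f'/f|\le CRT_R$, and
\[
\E\left|\frac{f'(\zeta)}{f(\zeta)}\right|\le C\sum_{R=1}^\infty Re^{-(R-1)^2}\,\E T_R\le CH\sum_{R=1}^\infty Re^{-(R-1)^2}\,\E(1+\|a'\|+4R\|b\|)^4 .\qedhere
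\]
\end{proof}

We use the setting of Section \ref{sec:frames}, with $g\in[L^{-1},L]$ and $L$ large. The field $a=g\rho*(\xi_1+i\xi_2)$ is circular. Summing over unit squares gives $\E\|a\|_{C^1}^q\le C_qL^2g^q\le C_qL^{2q}$ for $q\ge2$. So with probability at least $1-CL^{-10}$,
\begin{equation}\label{eq:crude}
\|a\|_{C^1}\le L^3 .
\end{equation}
Let $\Omega=B_{L/4}(0)$.

\begin{lemma}\label{lemma:frame}
With probability at least $1-CL^{-10}$, there is a continuous function $m:\Omega\to\mathrm{SL}_2(\C)$ such that $2\bar\ptl m+am=0$ in the interior and $\sup|m|\le L^C$.
\end{lemma}

\begin{proof}
\emph{Step 1: construction.} On matrix-valued functions in $L^2(\Omega)$, define
\[
\mathsf Kf(z):=\frac1{2\pi}\int_\Omega\frac{a(z')f(z')}{z-z'}\,dz',
\]
where $dz'$ is area measure. The kernel of $\mathsf K^2$ is bounded by $C\|a\|_\infty^2\log(CL/|z-z'|)$. So $\mathsf K^4$ has trace norm at most $CL^4\|a\|_\infty^4$. We use standard properties of Fredholm determinants \cite[Chapter 3]{Sim}: $\det(1+T)$ is entire in the trace class operator $T$, is bounded by $e^{\|T\|_1}$, and is nonzero exactly when $1+T$ is invertible.

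Thus $\mc P_0(a)=\det(1-\mathsf K^4)$ satisfies the hypotheses of Lemma \ref{lemma:nev} on $C(\T_L^2,\slc)$, with $H=L^C$. Hence $1+\mathsf K$ is almost surely invertible. Put
\[
m:=(1+\mathsf K)^{-1}I=(1-\mathsf K^4)^{-1}f_0,\qquad f_0:=(1-\mathsf K+\mathsf K^2-\mathsf K^3)I,\qquad \mc I(a):=\int_\Omega am .
\]
The formula $m=I-\mathsf Km$ extends $m$ to a continuous function on $\C$ that is locally in $W^{1,q}$ for all finite $q$. It satisfies $2\bar\ptl m=-1_\Omega am$, and $m=I-\mc I/(2\pi z)+O(|z|^{-2})$ at infinity. Since $a$ is traceless, $\det m$ is entire, and so $\det m=1$.

\emph{Step 2: the derivative of $\mc I$.} Let $\dot m$ be the derivative of $m$ as $a$ varies in the direction $b$. Then $2\bar\ptl(m^{-1}\dot m)=-1_\Omega m^{-1}bm$, and $m^{-1}\dot m$ vanishes at infinity. Comparing the coefficients of $1/z$ gives
\begin{equation}\label{eq:riccati}
D\mc I[b]=\int_\Omega m^{-1}bm .
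\end{equation}
Each matrix entry of $\mc I$ has the form $\lambda((1-\mathsf K^4)^{-1}f_0)$, where $\lambda(f)$ is the corresponding entry of $\int_\Omega af$. By the formula for a rank one perturbation, one plus this entry equals $\mc P_\lambda/\mc P_0$, where $\mc P_\lambda=\det(1-\mathsf K^4+f_0\otimes\lambda)$. The function $\mc P_\lambda$ also satisfies the hypotheses of Lemma \ref{lemma:nev} with $H=L^C$. Taking logarithmic derivatives, we obtain
\begin{equation}\label{eq:logder}
\E\frac{|D\mc I[b]|}{1+|\mc I|}\le L^C\|b\|_{\rm CM}.
\end{equation}

\emph{Step 3: comparison.} Consider the directions $b=\phi S^\nu$, where $\phi\ge0$ is a standard smooth bump function of integral one and radius $L^{-10}$, centered at a point of $L^{-10}\Z^2$ and supported in $\Omega$. There are at most $CL^{22}$ of them. By Assumption \ref{ass:B}, $\|b\|_{\rm CM}\le Cg^{-1}\|\phi\|_{H^s}\le L^C$. By \eqref{eq:logder} and a union bound, with probability at least $1-CL^{-10}$ we have \eqref{eq:crude} and $|D\mc I[b]|\le L^C(1+|\mc I|)$ for all these $b$.

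On this event let $\Theta=\max_\Omega|m|\ge1$, attained at $z_*$. From $m=I-\mathsf Km$ we get $|m(z)-m(z_*)|\le CL^4\Theta|z-z_*|^{1/2}$. So $|m-m(z_*)|\le C\Theta/L$ on the support of one of the bumps. The same bound holds for $m^{-1}$, which is the adjugate of $m$. By \eqref{eq:riccati} and \eqref{eq:su2}, one of the directions has $|D\mc I[b]|\ge c\Theta^2$. Since $|\mc I|\le CL^5\Theta$, we conclude that $\Theta^2\le L^C\Theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:w}]
Work on the event where \eqref{eq:crude} and the conclusion of Lemma \ref{lemma:frame} hold. By elliptic regularity, $m$ is $C^3$ in the interior of $\Omega$. Let $k$ be the link from the zero connection to $\bA$ with $k(0)=m$, and let $u=\log|k|^2\ge0$. Since $|\ptl_tu|\le2\|F_{\bA}(0)\|_\infty\le CL^6$, we have $u\le L^9$ for $t\le\ell^2$. The function
\[
\psi(t,x)=e^{t/\ell^2}\big(\cosh(x_1/\ell)+\cosh(x_2/\ell)\big)
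\]
solves the heat equation. It is at most $10$ on $[0,\ell^2]\times B_\ell(0)$, and it exceeds $L^9+10$ for $|x|\ge L/8$ when $L$ is large. So $w=\max\{u+10-\psi,0\}$, extended by zero, is a subsolution on the whole plane. By the maximum principle, $w\le\sup u(0)+10\le C_*\log L$. On $[0,\ell^2]\times B_\ell(0)$ we have $|w-u|\le10$, and \eqref{eq:w} follows from Proposition \ref{prop:curv}.
\end{proof}

\subsection{Removing the logarithm}

Fix $K=2^b\ge16$ and a threshold $y$, and let $r_j=K^j$. For $j\ge2$, a \emph{trap of level $j$} is a disc $B_r(z)$ with $r\in(r_{j-2},r_{j-1}]$ and $Y(z,r)>y$. Distances to a trap are measured to its center. The next lemma is deterministic.

\begin{lemma}\label{lemma:chain}
Given $K$, $\kappa\ge1$ and $\delta\in(0,1)$, there are $y$ and $n_0$ with the following property. Suppose that $n\ge n_0$, that $\ell\ge n^2r_n$, and that $w$ is a subsolution on $[0,\ell^2]\times\R^2$ satisfying \eqref{eq:w} and $0\le w\le\kappa n$. Then there is a point $x_0$ such that fewer than $\delta n$ levels $j\le n$ have a trap within distance $2r_j$ of $x_0$.
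\end{lemma}

\begin{proof}
Let $H=10/\delta$. Put $t_0=0$ and $t_j=r_j^2$ for $j\ge1$. Call a pair $(j,x)$ \emph{marked} if there is a trap of level $j$ within distance $(H+2)r_j$ of $x$. We go backwards in time from $(t_n,0)$, looking for larger values of $w$.

\emph{Step 1: an ordinary step.} Fix $i<j\le n$ and $x$, and let
\[
U_i=\max_{x'}\big(w(t_i,x')-\kappa|x'-x|/r_j\big),\qquad \bar w(t,z)=U_i+\kappa r_j^{-1}\sqrt{|z-x|^2+4t}.
\]
The function $\bar w$ is a concave function of a solution of the heat equation, so it is a supersolution. Hence $w\le\bar w$ for $t\ge t_i$. In particular,
\begin{equation}\label{eq:step1}
U_i\ge w(t_j,x)-2\kappa .
\end{equation}

\emph{Step 2: a step near a trap.} Suppose that $(j,x)$ is marked and $|x|\le3nr_n$. We claim that if $y$ is large in terms of $K,\kappa,\delta$, then for some $i<j$,
\begin{equation}\label{eq:step2}
U_i\ge w(t_j,x)-2\kappa+\kappa H(j-i).
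\end{equation}
Let $B_r(z)$ be the trap. The solution $\bA$ is a competitor in Definition \ref{def:Y}. So there is a point $(t,z')\in(0,r^2]\times B_r(z)$ with $t|F_{\bA}(t,z')|>y(r^2/t)^4$. Let $P=P_{\sqrt{t/2}}(t,z')$, which lies in $[0,\ell^2]\times B_\ell(0)$ if $n_0$ is large. Let $i$ be the largest index with $t_i\le t/2$. Then $i<j$ and $t<2t_{i+1}$.

On $P$ we have $w\le\bar w$, and $\bar w$ varies by at most $\kappa$. By \eqref{eq:w}, for large $y$ the average of $\bar w-w$ over $P$ is at least
\[
\dfc_Pw-\kappa\ge c\sqrt y\,(r^2/t)^2 .
\]
So at some time $t'\in[t/2,t]$, the integral of $\bar w-w$ over $B_{\sqrt{t/2}}(z')$ is at least $c\sqrt y\,r^4/t$. The heat kernel from this disc at time $t'$ to the point $(t_j,x)$ is at least $c_\delta/t_j$. Since $\bar w-w$ is a nonnegative supersolution,
\[
U_i+2\kappa-w(t_j,x)\ge c_\delta\sqrt y\,\frac{r^4}{t\,t_j}\ge c_\delta K^{-8}\sqrt y\,\frac{t_j}{t}\ge c_{\delta,K}\sqrt y\,K^{2(j-i)}.
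\]
This gives \eqref{eq:step2} for large $y$.

\emph{Step 3: the chain.} Start with $x_n=0$, and suppose that we have reached $x_j$. If $(j,x_j)$ is not marked, let $i=j-1$. If it is marked, take $i$ from Step 2. In both cases, let $x_{j-1}=\dots=x_i$ be a maximizer in the definition of $U_i$ with $x=x_j$, and continue from $x_i$. Summing \eqref{eq:step1} and \eqref{eq:step2} and using $0\le w\le\kappa n$, we get at every stage
\[
\sum_{j>i}\frac{|x_j-x_{j-1}|}{r_j}+H\,\#\{j>i:(j,x_j)\text{ is marked}\}\le3n .
\]
(The factor $j-i$ in \eqref{eq:step2} pays for the levels that were skipped.) In particular $|x_i|\le3nr_n$, so the construction continues down to $x_0$. At most $3n/H$ of the pairs $(j,x_j)$ are marked. Also,
\[
\sum_{j=1}^n\frac{|x_j-x_0|}{r_j}\le\sum_{i=1}^n\frac{|x_i-x_{i-1}|}{r_i}\sum_{j\ge i}K^{i-j}\le6n,
\]
so at most $6n/H$ levels have $|x_j-x_0|>Hr_j$. Every level with a trap within distance $2r_j$ of $x_0$ is of one of these two kinds, and $9n/H<\delta n$.
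\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:density}]
Choose $K=2^b$ so large that $4K^4e^{-p^2K/16}\le1$. Let $\kappa=\max\{1,2C_*\log K\}$ and $\delta=p/2$, and take $y$ from Lemma \ref{lemma:chain}. None of these choices involves $g$. Call a level $j\ge2$ \emph{active} if $\p(Y_i>y)>p$ for some $i$ with $2^i\in(r_{j-2},r_{j-1}]$. Each level contains $b$ values of $i$. So it suffices to show that, for large $n$, fewer than $pn$ levels $j\le n$ are active.

Suppose that at least $pn$ are active, and take $L=K^{2n}$. Fix $z\in\Z^2$. For each active level $j\le n$, choose $i$ as above and consider the $K/8$ discs of radius $2^i$ centered at
\[
z+(4lr_{j-1},0),\qquad 1\le l\le K/8 .
\]
All these discs, over all active levels, remain disjoint in $\T_L^2$ when their radii are increased by $1$. So the events that they are traps are independent. A given active level has no trap among its discs with probability at most $e^{-pK/8}$. The probability that this happens for at least $pn/2$ active levels is at most $2^ne^{-p^2Kn/16}$.

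Take a union bound over the $K^{4n}$ values of $z$ modulo $L$. With probability at least $1-2^{-n}$, every point of $\R^2$ has a trap of level $j$ within distance $2r_j$ for at least $pn/2$ levels $j\le n$. For large $n$ we have $g\in[L^{-1},L]$ and $\ell\ge n^2r_n$, and this event intersects the event of Proposition \ref{prop:w}. Since $C_*\log L\le\kappa n$, this contradicts Lemma \ref{lemma:chain}.
\end{proof}

\subsection{Loss of memory}

In this section we work on the unit torus, $N$ is large, and constants may depend on $g,\Phi,B$. We write $e_n(x)=e^{2\pi in\cdot x}$. Inner products and derivatives are extended complex-linearly.

A \emph{polynomial of degree at most $l$} in $\xi$ is an element of the sum of the Wiener chaoses of order at most $l$. We use the following facts \cite[Sections 1.2--1.3]{Nua}. Let $V$ be an $L^2(\T^2,\lalg^2)$-valued function of $\xi$, let $\delta(V)$ be its Gaussian divergence, and let $\xi'$ be an independent copy of $\xi$. If $\Psi$ and $V$ are in the Gaussian Sobolev space $\mathbb D^{1,2}$, then
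\begin{equation}\label{eq:ibp}
\E\,D\Psi[V]=\E[\Psi\,\delta(V)],\qquad \E|\delta(V)|^2\le\E\|V\|_{L^2}^2+\E\|DV[\xi']\|_{L^2}^2 .
\end{equation}
If $V$ has degree at most $l$, then the last term is at most $l\,\E\|V\|_{L^2}^2$.

\medskip\noindent\emph{The interpolation.} We join the two laws in Proposition \ref{prop:ward} by the fields
\[
A=\tau B+\sR_\tau\xi,\qquad 0\le\tau\le1,
\]
where $\sR_\tau$ is a Fourier multiplier. For a shift, we take $\sR_\tau(n)=g\hat\rho(n/N)$. For a center transformation, say with $j=1$, we take
\[
B=(i\pi\sigma_3,0),\qquad \sR_\tau(n)=g\hat\rho\Big(\frac{n_1+\tau\mathsf Q}N,\frac{n_2}N\Big),\qquad \mathsf Q:=\ad(\sigma_3/2).
\]
The operator $\mathsf Q$ is Hermitian on $\slc$, with eigenvalues $0,\pm1$. Since $\rho$ is even, $\sR_\tau$ preserves $\lalg$-valued functions. We have $\sR_1=\Ad_\sigma^{-1}\sR_0\Ad_\sigma$, and $\Ad_\sigma\xi$ is a white noise. So $B+\sR_1\xi$ has the law of $(\bA_N^0)^\sigma$. All the estimates below are uniform in $\tau$.

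\medskip\noindent\emph{A cutoff.} Let $\Lambda=N\log N$ and $\mc H=H^{14}(\T^2,\lalg^2)$. For a small constant $c_0>0$, put
\[
\Xi(A)=\|A\|_{\mc H}^2+\int_{\T^2}e^{c_0|A|^2/N^2},\qquad \vartheta=\vartheta_0(N^{-100}\Xi),\qquad \tPhi=\vartheta\Phi,
\]
where $\vartheta_0$ is a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Since $\E\Xi\le CN^{30}$, we have $\p(\Xi>N^{100})\le CN^{-70}$.

On the support of $\vartheta$ we have $\|A\|_{C^1}\le CN^{50}$, so $|A|\ge\|A\|_\infty-1$ on a disc of radius $cN^{-50}$. The exponential integral then gives $\|A\|_\infty\le CN\sqrt{\log N}\le\Lambda/2$. It follows that $|D\vartheta[V]|\le C\|V\|_{\mc H}$. So for any random $V$,
\begin{equation}\label{eq:cut}
\E|D\vartheta[V]|\le CN^{-35}\big(\E\|V\|_{\mc H}^2\big)^{1/2}.
\end{equation}
The support of $\vartheta$ is relatively compact in $H^{12}$. By Theorem \ref{thm:classical}, $D\tPhi$ is therefore bounded for each fixed $N$, which justifies differentiating under expectations below.

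Integrating by parts in a direction $V$ costs the norm of $\sR_\tau^{-1}V$. The next lemma shows that this cost stops growing at frequency $\Lambda$. Let
\[
\omega_n=\Big(1+\frac{\min\{|n|,\Lambda\}}N\Big)^{s},\qquad \|V\|_\sharp^2=\E\sum_{n\in\Z^2}\omega_n^2|\hat V(n)|^2 .
\]

\begin{lemma}\label{lemma:sharp}
If $V$ is an $\mc H$-valued polynomial of degree at most $3$, then
\[
|\E\,D\tPhi(A)[V]|\le C\|V\|_\sharp+CN^{-35}\big(\E\|V\|_{\mc H}^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto frequencies $|n|>\Lambda$. For $(1-\Pi)V$, the bound follows from \eqref{eq:ibp} applied to $\sR_\tau^{-1}(1-\Pi)V$. So assume that $V=\Pi V$, and view $V$ as an $\slc$-valued function. Then $\|V\|_\sharp^2\ge(\log N)^{2s}\,\E\|V\|_{L^2}^2$.

Let $a^\flat$ be a smooth pointwise truncation of $a=A_1+iA_2$, with bounded Lipschitz constant, such that $|a^\flat|\le\Lambda$, and $a^\flat=a$ where $|a|\le\Lambda/2$. On the range of $\Pi$, the inverse of $2\bar\ptl$ has norm at most $1/(2\pi\Lambda)$. So a Neumann series gives a unique $\eta=\Pi\eta$ with
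\[
2\bar\ptl\eta+\Pi[a^\flat,\eta]=V,\qquad \|\eta\|_{L^2}\le C\Lambda^{-1}\|V\|_{L^2}.
\]
Let $V_0=-(1-\Pi)[a^\flat,\eta]$. On the support of $\vartheta$ we have $V=\bar\nabla\eta+V_0$, and $\eta\in H^{15}$ by elliptic regularity.

We have $\|V_0\|_{L^2}\le C\|V\|_{L^2}$. Differentiating the equation for $\eta$ gives
\[
\|DV_0[\xi']\|_{L^2}\le C\|DV[\xi']\|_{L^2}+C\Lambda^{-1}\|\sR_\tau\xi'\|_\infty\|V\|_{L^2}.
\]
Now $\E\|\sR_\tau\xi'\|_\infty^2\le CN^2\log N$, and $\sR_\tau^{-1}(1-\Pi)$ has norm at most $C(\log N)^s$. So \eqref{eq:ibp} gives $|\E\,D\tPhi[V_0]|\le C\|V\|_\sharp$.

For the other term, write $D\tPhi[V-V_0]=\vartheta\,D\Phi[\bar\nabla\eta]+\Phi\,D\vartheta[V-V_0]$. Since $\E\|F_A\|_\infty\le CN^2\log N\le C\Lambda^2$, Lemma \ref{lemma:complex} and the Cauchy--Schwarz inequality bound the expectation of the first summand by $C\|V\|_\sharp$. For the second we use \eqref{eq:cut} and $\|V_0\|_{\mc H}\le C\Lambda^{14}\|V\|_{L^2}\le C\|V\|_{\mc H}$.
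\end{proof}

For a trigonometric polynomial $\chi$ with values in $\slc$, and a function $G$ of finitely many Fourier coefficients of $\xi$, let $\mc L_\chi G=DG[\,[\xi,\chi]\,]$. This is the derivative of $G$ under a pointwise rotation of the noise. Let $q$ range over the points of $\Z^2$ with $1\le|q|\le\sqrt N$, and let $p_q$ be the probability weights proportional to $|q|^{-2}$. Then
\begin{equation}\label{eq:weights}
\sum_qp_q^2|q|^2=\Big(\sum_q|q|^{-2}\Big)^{-1}\le\frac C{\log N}.
\end{equation}

\begin{lemma}\label{lemma:ward}
Fix $\nu$, and let $\chi_q=e_qS^\nu$. Let $G_q$ be complex polynomials of degree at most $2$ in finitely many Fourier coefficients of $\xi$, with $\E|G_q|^2\le1$. Then
\[
\Big|\sum_qp_q\,\E\big[\tPhi(A)\,\mc L_{\chi_q}G_q\big]\Big|\le C\sqrt{\frac{\log\log N}{\log N}} .
\]
\end{lemma}

\begin{proof}
The law of $\xi$ is invariant under pointwise rotations, and $\Phi$ is gauge invariant. These two facts give
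\[
\E[\tPhi\,\mc L_\chi G]=-\E\big[G\,D\tPhi[\sR_\tau[\xi,\chi]]\big],\qquad D\Phi\big[d\chi+[A,\chi]\big]=0,
\]
first for $\lalg$-valued $\chi$ and then for complex $\chi$ by linearity. Adding them and using \eqref{eq:cut}, we obtain the Ward identity
\[
\E[\tPhi\,\mc L_{\chi_q}G_q]=\E\,D\tPhi[G_q(V_q'+V_q'')]+O(N^{-10}),
\]
where
\[
V_q'=d\chi_q+\tau[B,\chi_q],\qquad V''_q=[\sR_\tau\xi,\chi_q]-\sR_\tau[\xi,\chi_q].
\]
Here we used that, by hypercontractivity, the $\mc H$-norms of all these fields multiplied by $G_q$ have root mean square at most $CN^{22}$. By Lemma \ref{lemma:sharp}, applied to real and imaginary parts, it remains to bound the $\sharp$-norms of $\sum p_qG_qV_q'$ and $\sum p_qG_qV_q''$.

The field $V_q'$ is deterministic, its norm is at most $C|q|$, and its Fourier support is within a bounded distance of $q$. So $\|\sum p_qG_qV_q'\|_\sharp^2\le C\sum p_q^2|q|^2$.

By Assumption \ref{ass:B}, $\hat V_q''(n)=c_q(n)\hat\xi(n-q)$, where the matrices $c_q(n)$ satisfy $|c_q(n)|\le C|q|\hat\rho(n/N)/(N+|n|)$. Therefore
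\begin{equation}\label{eq:cq}
\sum_n\omega_n^2|c_q(n)|^2\le C|q|^2\log\log N,\qquad \sup_n\omega_n^2|c_q(n)|^2\le C/N .
\end{equation}
For fixed $n$, the components of the $\hat\xi(n-q)$ are the pairings of $\xi$ with an orthonormal family of functions $h$. Using $G\langle\xi,h\rangle=\delta(Gh)+DG[h]$, then \eqref{eq:ibp} and Jensen's inequality, we get
\[
\E\Big|\sum_qp_qG_q\hat V_q''(n)\Big|^2\le C\sum_qp_q^2|c_q(n)|^2+C\sum_qp_q|c_q(n)|^2\,\E|D_{q-n}G_q|^2 .
\]
Here $D_lG$ is the vector of derivatives of $G$ in the directions $e_l\otimes\lalg^2$, so that $\sum_l\E|D_lG_q|^2\le2$. Multiply by $\omega_n^2$, sum over $n$, and apply \eqref{eq:cq}. This gives
\[
\Big\|\sum_qp_qG_qV''_q\Big\|_\sharp^2\le C\log\log N\sum_qp_q^2|q|^2+C/N .
\]
The lemma now follows from \eqref{eq:weights}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ward}]
Since $\E|\Phi-\tPhi|\le CN^{-70}$, it suffices to bound
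\[
\ptl_\tau\E\tPhi(A)=\E\,D\tPhi[B]+\E\,D\tPhi[(\ptl_\tau\sR_\tau)\xi].
\]
By \eqref{eq:ibp}, the first term is $\E[\tPhi\langle\xi,h\rangle]$, where $h=\sR_\tau^{-1}B$ is bounded in $L^2$. We have $\mc L_\chi\langle\xi,h'\rangle=\langle\xi,[\chi,h']\rangle$ for any $h'$. So by \eqref{eq:su2}, for every $q$,
\[
\langle\xi,h\rangle=-\frac14\sum_\nu\mc L_{e_qS^\nu}\langle\xi,e_{-q}[S^\nu,h]\rangle .
\]
Average over $q$ with the weights $p_q$. Lemma \ref{lemma:ward} then bounds the first term.

The second term occurs only for a center transformation. Let $\mathsf M$ be the Fourier multiplier with symbol
\[
\mu(n)=N^{-1}(\ptl_1\log\hat\rho)(n/N)\,1\{|n|\le N(\log N)^2\}.
\]
By Assumption \ref{ass:B},
\begin{equation}\label{eq:mu}
\sum_n\mu(n)^2\le C\log\log N,\qquad \sum_n|\mu(n-q)-\mu(n)|^2\le C|q|/N,
\end{equation}
and also
\[
\|(\ptl_\tau\sR_\tau-\sR_\tau\mathsf M\mathsf Q)\xi\|_\sharp^2\le C\sum_n(N+|n|)^{-4}+C\sum_{|n|>N(\log N)^2}\frac{(\Lambda/|n|)^{2s}}{|n|^2}\le C(\log N)^{-2s}.
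\]
Define $\mc J(\phi)=\langle\xi,\mathsf M[\phi,\xi]\rangle$. The operator $\mathsf M\mathsf Q$ has finite rank and trace zero. So Lemma \ref{lemma:sharp} and \eqref{eq:ibp} show that the second term is $\E[\tPhi\,\mc J(\sigma_3/2)]+O((\log N)^{-s})$.

A direct computation gives
\[
\mc L_\chi\mc J(\phi)=\mc J([\chi,\phi])+\langle\xi,[\ad_\chi,\mathsf M]\ad_\phi\xi\rangle .
\]
Take $\chi=e_qS^\nu$ and $\phi=\phi_{q,\nu}:=-\frac14e_{-q}[S^\nu,\sigma_3/2]$. The operator in the last term is then the Fourier multiplier $\mu(n-q)-\mu(n)$ times a fixed matrix. It has trace zero, so by \eqref{eq:mu} the last term has root mean square at most $CN^{-1/4}$. Hence, for every $q$,
\[
\mc J(\sigma_3/2)=\sum_\nu\mc L_{e_qS^\nu}\mc J(\phi_{q,\nu})+O(N^{-1/4})\quad\text{in }L^2(\p).
\]
Each $\mc J(\phi_{q,\nu})$ is centered, and its variance is at most $C\log\log N$ by \eqref{eq:mu}. Averaging over $q$ and applying Lemma \ref{lemma:ward}, we bound the second term by $C\log\log N/\sqrt{\log N}$.
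\end{proof}

\appendix

\section{Deterministic PDE proofs}\label{app}

We write $\Delta_\nabla=\nabla_1^2+\nabla_2^2$. Equation \eqref{eq:YM} gives $\ptl_tF=\Delta_\nabla F$. Suppose that a matrix-valued function $\phi$ solves $\ptl_t\phi=\Delta_\nabla\phi$, where $\nabla$ is formed from two solutions $A,A'$ as in Section \ref{sec:det}. Then
\begin{equation}\label{eq:bochner}
(\Delta-\ptl_t)|\phi|^2=2|\nabla\phi|^2,\qquad (\ptl_t-\Delta)|\nabla\phi|^2\le C(|F|+|F'|)|\nabla\phi|^2 .
\end{equation}
No derivative of the curvature appears in the second formula: the one produced by commuting $\nabla_j$ with $\Delta_\nabla$ cancels the one produced by $\ptl_tA_j$ and $\ptl_tA'_j$. By the first formula and Kato's inequality, $|\phi|$ is a subsolution.

We use two standard facts about a nonnegative subsolution $v$. The first is the mean value inequality $v(t,x)\le Cr^{-4}\int_{P_r(t,x)}v$. The second follows from the Gaussian bound on the exit time of Brownian motion: if $v(0,\cdot)=0$ on $B_\delta(x)$, then
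\begin{equation}\label{eq:exit}
v(t,x)\le4e^{-\delta^2/(8t)}\sup_{[0,t]\times B_\delta(x)}v .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lemma:link}]
If $\ptl_tk=-i\mc Fk$, then \eqref{eq:YM} gives $\ptl_t\bar\nabla k=-i\mc F\bar\nabla k$. Also $\det k$ is constant in time, since $F$ and $F'$ are traceless. This proves the first claim. The second follows from the product rule.

Since $(\nabla_1-i\nabla_2)\bar\nabla=\Delta_\nabla+i\mc F$, a link satisfies $\ptl_tk=\Delta_\nabla k$. Let $u=\log|k|^2$ and $\omega=|\nabla k|/|k|$. From $\nabla_2k=i\nabla_1k$ we get $|\nabla u|^2=4|\Tr(k^*\nabla_1k)|^2/|k|^4\le2\omega^2$. So by \eqref{eq:bochner},
\begin{equation}\label{eq:u}
(\Delta-\ptl_t)u=2\omega^2-|\nabla u|^2\ge0 .
\end{equation}
The same computation applies to the symmetric powers of $k$. The functions $\frac1{2l}\log|\mathrm{Sym}^lk|^2$ converge uniformly to $\log\|k\|_{\rm op}$, so this too is a subsolution. The claim for $|F|$ was noted above.
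\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curv}]
By scaling, take $P=P_1$, where we abbreviate $P_r=P_r(0,0)$. Let $u$ and $\omega$ be as in \eqref{eq:u}, and let $X=1+\dfc_Pu$ and $y=|F'(0,0)|$.

\emph{Step 1: the case where $|F'|\le2^{10}y$ on $P$.} We may assume that $\sup_P|F|\le\varep y$, for a small absolute constant $\varep$. Put $\lambda=\varep/X$ and $v=\exp(\lambda(u-\sup_Pu))$. Then $v\le1$ and $\int_P(1-v)\le C\varep$. By \eqref{eq:u}, $(\Delta-\ptl_t)v\ge2\lambda^2\omega^2v$. Let $\psi$ be a smooth cutoff function that equals $1$ on $P_{1/2}$ and vanishes near the bottom and the sides of $P$. Testing the last inequality and \eqref{eq:bochner} against $\psi^2$ gives
\begin{equation}\label{eq:cacc}
\int_P\psi^2v\omega^2\le C\lambda^{-2},\qquad \int_P\psi^2\big(|\nabla F|^2+|\nabla F'|^2\big)\le Cy^2 .
\end{equation}

Let $f=|\mc Fk|/|k|$. By \eqref{eq:su2}, $|F'|\le\sqrt2f+|F|$. The mean value inequality gives
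\[
y\le C\int_{P_{1/2}}|F'|\le C\int_{P_{1/2}}vf+C\varep y .
\]
Fixing $\varep$ small, we obtain $y^2\le C\int_P\psi^2vf^2$. Now $f^2=|k|^{-2}\Tr((-i\mc Fk)^*\Delta_\nabla k)$. Integrate by parts in space and use $|\nabla u|\le2\omega$, followed by \eqref{eq:cacc}. This gives
\[
\int_P\psi^2vf^2\le C\int_Pv\Big(\psi y\omega+\psi^2y\omega^2+\psi^2(|\nabla F|+|\nabla F'|)\omega\Big)\le Cy\lambda^{-2}.
\]
Hence $y\le CX^2$.

\emph{Step 2: the general case.} We may assume that $y>0$. Choose $r\in[0,1)$ maximizing $(1-r)^{10}\sup_{P_r}|F'|$. Let $y'=\sup_{P_r}|F'|$, attained at $(t',x')$. Let $\delta=(1-r)/2$ and $P'=P_\delta(t',x')\subseteq P_{r+\delta}$. Then $|F'|\le2^{10}y'$ on $P'$, and $\dfc_{P'}u\le\delta^{-4}\dfc_Pu$. Step 1, rescaled to $P'$, gives $\delta^2y'\le C\delta^{-8}X^2+C\delta^2\sup_P|F|$. The proposition follows, since $y\le(2\delta)^{10}y'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:local}]
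Write $\dist=\dist(A,A')$. Choose radii $3/4=r_0<r_1<\dots<1$ with $r_{j+1}-r_j=c2^{-j/4}$, and let $M_j$ be the supremum of $\dist$ over $[0,2^{-j}]\times B_{r_j}(0)$. We have $|\ptl_t\dist|\le|F|+|F'|\le yt^{-5}$. Use this on $[2^{-j-1},2^{-j}]$, and use \eqref{eq:exit} on $[0,2^{-j-1}]$. We get
\[
M_j\le C2^{4j}y+4\exp(-c2^{j/2})M_{j+1}.
\]
The sequence $M_j$ is bounded, because $\dist$ is continuous. Iterating gives $M_0\le Cy$. One more application of \eqref{eq:exit} gives the bound on $\dist$.

Next let $x\in B_{1/4}(0)$ and $r=t^{5/2}/4$. On $P_r(t,x)$ we have $r^2(|F|+|F'|)\le Cy$. By the second formula in \eqref{eq:bochner}, $|\nabla k|^2$ satisfies the mean value inequality there, with a constant depending on $y$. Testing the first formula against a cutoff function, we obtain
\[
|\nabla k(t,x)|^2\le C_yr^{-4}\int_{P_{r/2}(t,x)}|\nabla k|^2\le C_yr^{-2}\sup_{P_r(t,x)}\big(|k|^2-2\big).
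\]
Since $|k|^2-2=4\sinh^2\dist$, the bound on $\nabla k$ follows.

For the last claim, rescale these bounds to small discs centered on $\gamma$. Let $U,U'$ be the parallel transports of $A(t),A'(t)$ along $\gamma$. The derivative of $U'^{-1}kU$ along $\gamma$ is $U'^{-1}(\nabla_{\dot\gamma}k)U$. So the traces of the two holonomies differ by at most $\mathrm{length}(\gamma)\sup_\gamma|k|\sup_\gamma|\nabla k|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
Rescale so that the discs have radius $1$ and the grid has spacing $1/64$. For each grid point $x$ of the torus, choose a solution $A^x$ on $[0,1]\times B_1(x)$ with initial data $A(0)$ and with $t^5|F_{A^x}|\le y$. For a small absolute constant $\tau$, let
\[
M=\max_x\sup_{[0,\tau]\times B_{1/32}(x)}\dist(A,A^x)<\infty .
\]
A point $z\in B_{1/2}(x)$ lies in $B_{1/32}(x')$ for some grid point $x'$. Both $A^x$ and $A^{x'}$ are defined on $B_{1/2}(z)$. So Lemma \ref{lemma:local} gives $\dist(A^x,A^{x'})(t,z)\le Cy$ for $t\le1/4$. By the triangle inequality,
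\[
\dist(A,A^x)\le M+Cy\quad\text{on }[0,\tau]\times B_{1/2}(x).
\]
Now \eqref{eq:exit} with $\delta=1/4$ gives $M\le\frac12(M+Cy)$ if $\tau$ is small. So $M\le Cy$.

Thus the link $k$ from $A^x$ to $A$ satisfies $0\le\log|k|^2\le C(1+y)$ on $[0,\tau]\times B_{1/2}(x)$. Apply Proposition \ref{prop:curv} on $P_{\sqrt{t/2}}(t,z)$, for $t\le\tau$ and $z\in B_{1/32}(x)$. This gives $t\|F_A(t)\|_\infty\le C(1+y)^2+Cyt^{-4}$ for $t\le\tau$. For later times, we use that $\|F_A(t)\|_\infty$ is non-increasing.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:complex}]
Write $\eta=\chi+i\beta$ with $\chi,\beta$ taking values in $\lalg$. Extend them to positive times by
\[
\ptl_t\beta=\Delta_\nabla\beta,\qquad \ptl_t\chi=[F,\beta].
\]
The variation of $F$ in the direction $\bar\nabla\eta$ is $\dot F=\Delta_\nabla\beta+[F,\chi]$, so that $\ptl_t\eta+i[F,\eta]=i\dot F$. Together with $\ptl_ta=i\bar\nabla F$, this gives
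\[
\ptl_t(\bar\nabla\eta)=i\bar\nabla\dot F+i[\bar\nabla\eta,F],
\]
which is the linearization of \eqref{eq:YM}. Solutions $V$ of the linearized equation are unique, because they satisfy $\ptl_t\|V\|_{L^2}^2\le C\|F\|_\infty\|V\|_{L^2}^2$. So the variation of $A(t)$ is $\bar\nabla\eta(t)$. The part $\bar\nabla\chi(t)$ is an infinitesimal gauge transformation. Hence the variation of $W_\gamma(A(t))$ is at most $C_\gamma\|\nabla\beta(t)\|_\infty$.

Since $|\beta|$ is a subsolution, $\|\beta(t/2)\|_\infty\le C_t\|\eta(0)\|_{L^2}$. By \eqref{eq:bochner}, the function
\[
(t'-t/2)|\nabla\beta(t')|^2+\big(1+Ct\|F_{A^0}\|_\infty\big)|\beta(t')|^2
\]
is a subsolution for $t'\in[t/2,t]$. So $\|\nabla\beta(t)\|_\infty^2\le C_t(1+\|F_{A^0}\|_\infty)\|\eta(0)\|_{L^2}^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:compact}]
Let $\|X_j\|_*\le M$ for all $j$, and fix an integer $l\ge1$. The orbits $X_j(1/l)$ have uniformly bounded curvature. By Uhlenbeck's theorem \cite{Uhl}, a subsequence has representatives that converge weakly in $W^{1,4}$, and hence uniformly. In the DeTurck gauge the flow is locally well-posed for continuous data and is smoothing. So along this subsequence the orbits converge smoothly at times slightly larger than $1/l$. By Theorem \ref{thm:classical}, they converge in $C^4$ at all later times, and the limit evolves by the flow. A diagonal argument in $l$ gives a limit $X\in\mc X$ with $\|X\|_*\le M$.
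\end{proof}

\end{document}
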